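# Almost Sure Recovery of Rough Conductivities from an Arbitrarily Small Window

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Calderón's problem on the torus of dimension $d\ge3$ when sources and measurements are confined to an arbitrarily small open set. We show that these data determine the conductivity within a deterministic class that contains almost every sample of every log-normal Matérn field, however small its Hölder exponent. The same holds for a large class of non-Gaussian stationary fields. The stochastic part of the proof is a renormalized normal form for the conjugated operator, which yields Carleman estimates outside a single null set. The deterministic part continues a mixed Green function up to the diagonal and identifies its singularity by duality on the universal cover.

## 1 Introduction

We consider the problem of recovering a positive function $\gamma$ on $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, $d\ge3$, from solutions of
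$$-\operatorname{div}(\gamma\nabla u_F)=F ,$$
when only a non-empty open set $E\subset\mathbb T^d$ is accessible. The data are the numbers
$$\mathcal N^E_\gamma(F,F')=\int F'u_F,\qquad F,F'\in C_c^\infty(E),\quad \int F=\int F'=0 .$$
This is the local form of Calderón's problem [C] on a closed manifold. It is also an idealized model of hydraulic tomography, in which pumping and pressure measurements take place in one small region.

With data on the whole boundary of a Euclidean domain, uniqueness was proved for smooth conductivities in [SU], for $C^1$ conductivities in [HT] and for Lipschitz conductivities in [CR]. It was recently extended to Hölder exponents above $0.8146\ldots$ in dimension three [Li], and above $\sqrt3-1$ in all dimensions $d\ge3$ [CJLT]. The latter paper also treats $W^{1,2}$ conductivities and announces the exponent $11/16$ for $d=3$. Uniqueness fails in $L^\infty$ [O1], and in $W^{s,p}$ for $sp<1/2$ [CJLT].

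Less is known for data on a small set. The real-analytic case was solved in [LU] and the smooth case only in [O2], see also [A1]. The partial data result for Hölder conductivities in [Li] requires them to agree near the entire boundary.

The conductivities used in statistical models are often much rougher. A standard choice is $\gamma=e^X$ with $X$ a Gaussian field of Matérn type, compare [DS]. For the exponential covariance, the samples are Hölder continuous only for exponents below $1/2$ and have no weak gradient. None of the uniqueness theorems above applies to them. We refer to [AN, A2] for statistical and stability results with random conductivities.

This article has two aims. The first is to show that two Carleman estimates, each involving a single conductivity, imply uniqueness from any window $E$. The second is to prove these estimates almost surely for stationary fields of any positive regularity.

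For the first aim we use the mixed Green function of [O2], together with the scheme introduced there of continuing it towards the diagonal and using its flux to transfer solutions. Such continuation results go back to the theory of separately harmonic functions [Ze]. The uniform estimate on shrinking spheres in [O2] requires smooth coefficients, and we replace it by an argument on the universal cover.

For the second aim we smooth the conductivity before the Liouville substitution, as in [PPU, Li, CJLT], and we use norms adapted to the symbol, as in [HT]. We renormalize by moving expectations into a convolution operator, an idea familiar from homogenization [Bo]. Matrix Khintchine inequalities were applied to random Schrödinger operators in [BDH].

The fields we allow are the following.

**Assumption 1.** We have $X=\sum_{k\ge1}X_k$, where the $X_k$ are independent stationary $C^2$ random fields on $\mathbb T^d$. The restrictions of $X_k$ to two sets at distance greater than $2^{-k}$ are independent. There is $\alpha>0$ such that, for all $q<\infty$ and $j=0,1,2$,
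$$\sup_{k}\ \mathbb E\Big[\big(2^{k(\alpha-j)}\|\nabla^jX_k\|_\infty\big)^q\Big]<\infty .$$

Neither Gaussianity nor isotropy is assumed, and there is no smallness condition.

### 1.1 Main Results

In Definition 2.2 we introduce a deterministic class of *admissible* conductivities. It does not depend on $E$ or on any probability law.

**Theorem 1.1.** *Let $d\ge3$, let $\gamma_1,\gamma_2$ be admissible and let $E\subset\mathbb T^d$ be open and non-empty. If $\mathcal N^E_{\gamma_1}=\mathcal N^E_{\gamma_2}$, then $\gamma_1=\gamma_2$ on $\mathbb T^d$.*

**Theorem 1.2.** *Under Assumption 1, almost surely $e^{X+h}$ is admissible for every $h\in C^1(\mathbb T^d)$.*

The two conductivities in Theorem 1.1 may therefore be drawn from different laws and coupled in any way. Taking $X=0$ shows that all positive $C^1$ functions are admissible.

**Remark 1.3.** Suppose that admissible $\gamma_1,\gamma_2$ agree on a small ball $E$ and have the same Dirichlet-to-Neumann map on $\mathbb T^d\setminus\bar E$. Gluing solutions along $\partial E$ gives $\mathcal N^E_{\gamma_1}=\mathcal N^E_{\gamma_2}$. Thus boundary measurements on one small hole suffice as well.

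**Remark 1.4.** We do not exclude that a typical sample has the same data as a conductivity which is not admissible. Moreover, Section 6 uses that $\mathbb T^d$ has no boundary. Bounded domains with an inaccessible part of the boundary are not covered.

### 1.2 Application: Log-Normal Matérn Conductivities

Let $\nu,m,c>0$, and let $X$ be the centred Gaussian field on $\mathbb T^d$ with covariance operator $c(m^2-\Delta)^{-\nu-d/2}$. The value $\nu=1/2$ gives the periodized exponential covariance.

**Corollary 1.5.** *Let $d\ge3$ and $\nu>0$. There is a Borel set $\mathcal X\subset C(\mathbb T^d)$ with $\mathbb P(X\in\mathcal X)=1$ such that, for every non-empty open $E$, the map $\gamma\mapsto\mathcal N^E_\gamma$ is injective on*
$$\{e^{f+h}:f\in\mathcal X,\ h\in C^1(\mathbb T^d)\}.$$
*In particular, $X$ is almost surely a Borel function of $\mathcal N^E_{e^X}$.*

The proof is in Appendix A. For a statistical consequence, fix a dense sequence $(F_i)$ of sources in $E$. Suppose that we repeatedly draw a pair $(i,j)$ from a law of full support and observe it together with $\mathcal N^E_\gamma(F_i,F_j)$ plus an independent standard Gaussian error. By Corollary 1.5 and Doob's theorem [Do], the posterior under the prior $e^X$ is consistent in the uniform norm at almost every true conductivity.

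### 1.3 Outline of the Paper

Section 2 fixes notation and defines admissibility. Section 3 constructs the normal form, and Section 4 deduces Theorem 1.2. In Section 5 we show that equal data give a local operator that maps solutions of one equation to solutions of the other. In Section 6 we show that this operator is the identity, which proves Theorem 1.1.

## 2 Setting and Notation

### 2.1 Conventions

Functions are real-valued, except for Fourier transforms and symbols. Functions on $\mathbb T^d$ are identified with periodic functions. A *conductivity* is a positive Hölder continuous function on $\mathbb T^d$. We write
$$L=\operatorname{div}\gamma\nabla,\qquad L_\rho=e^{-\rho\cdot x}Le^{\rho\cdot x}\quad(\rho\in\mathbb R^d).$$
A *solution* is an $H^1_{\rm loc}$ solution of $Lu=0$. We use Caccioppoli's inequality, local boundedness and interior $C^1$ estimates [GT, Ch. 8] without comment.

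We write $H^{\pm1}=H^{\pm1}(\mathbb R^d)$ and extend elements of $H^1_0(O)$ by zero. We set $\|u\|_{H^1_\tau}^2=\tau^2\|u\|_{L^2}^2+\|\nabla u\|_{L^2}^2$, with dual norm $H^{-1}_\tau$. For an operator, $\|T\|$ denotes its norm from $H^1$ to $H^{-1}$.

An operator has *range* $\ell$ if it enlarges supports by at most $\ell$. A *cutoff at scale* $\ell$ is a smooth function supported in a ball of radius $O(\ell)$ with $\nabla^j\chi=O(\ell^{-j})$. For cutoffs $\chi_z$ at scale $\ell\ge1$ with bounded overlap,
$$\sum_z\|\chi_zu\|_{H^{\pm1}}^2\lesssim\|u\|_{H^{\pm1}}^2,\qquad \Big\|\sum_z\chi_zu_z\Big\|_{H^{\pm1}}^2\lesssim\sum_z\|u_z\|_{H^{\pm1}}^2. \tag{2.1}$$
This is clear in $H^1$ and follows by duality in $H^{-1}$. If $T$ has range $\ell\ge1$, then localizing with (2.1) and subtracting a constant from $f$ on each piece gives
$$\|[T,f]\|\lesssim\ell\,\|\nabla f\|_\infty\|T\|. \tag{2.2}$$

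### 2.2 Admissible Conductivities

**Definition 2.1.** A smooth function $a$ is a *Carleman weight* at $x$ if $\nabla a(x)\ne0$ and $\nabla^2a(x)$ has positive trace on every two-dimensional subspace containing $\nabla a(x)$.

If $\nabla a\neq0$ on a compact set, then $e^{Ma}$ is a Carleman weight there for large $M$. The definition is conformally invariant. Indeed, passing to the metric $e^{2w}dx^2$ changes the Hessian by
$$(\nabla w\cdot\nabla a)I-\nabla w\otimes\nabla a-\nabla a\otimes\nabla w,$$
which has trace zero on these subspaces.

Fix an orthonormal basis of $\mathbb R^d$ such that each of its vectors has rationally independent coordinates. Let $\mathfrak E$ consist of these vectors and their negatives.

**Definition 2.2.** A conductivity is *admissible* if it has the following two properties.

**(C1)** For every $x_0$ and every Carleman weight $a$ at $x_0$, there are a ball $D$ centred at $x_0$ and a constant $C$ such that, for all large $\tau$,
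$$\|e^{\tau a}\varphi\|_{H^1}\le\tau^C\|e^{\tau a}L\varphi\|_{H^{-1}},\qquad\varphi\in H_0^1(D).$$

**(C2)** Let $\mathcal O\subset\mathbb R^d$ be the preimage of the complement of any closed ball of positive radius in $\mathbb T^d$. There is a constant $C$ such that, for $e\in\mathfrak E$, all large $\tau$ and $\varphi\in H^1_0(\mathcal O)$,
$$\|\varphi\|_{H^1_\tau}\le C\tau\|L_{\tau e}\varphi\|_{H_\tau^{-1}},\qquad \sup_x\|\varphi\|_{H^1_\tau(B(x,1/\tau))}\le(\log\tau)^C\|L_{\tau e}\varphi\|_{H_\tau^{-1}} .$$

By Carleman's usual argument, (C1) implies unique continuation: a solution on a connected open set that vanishes near one point vanishes identically.

### 2.3 A Matrix Inequality

For $n\times n$ matrices $T_z$, put $v^2=\max(\|\sum T_z^*T_z\|,\|\sum T_zT_z^*\|)$. For independent random signs $\varepsilon_z$, [Tr, Thm. 1.5] gives $\mathbb P(\|\sum\varepsilon_zT_z\|\ge t)\le2ne^{-t^2/2v^2}$. By symmetrization, independent centred random matrices therefore satisfy
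$$\mathbb E\Big\|\sum_zT_z\Big\|^q\le C_q(\log2n)^{q/2}\,\mathbb E\,v^q,\qquad q\ge1. \tag{2.3}$$

## 3 A Renormalized Normal Form

### 3.1 Reductions and Statement

We first reduce to bounded fields. Put $\alpha'=\min(\alpha,1)/2$, and let $\mathcal B_k$ be the set where $|\nabla^jX_k|>2^{k(j-\alpha')}$ for some $j\le2$. Let $\zeta_k$ be the mollification at scale $2^{-k}$ of the indicator of $\{\operatorname{dist}(\cdot,\mathcal B_k)>2^{1-k}\}$.

The fields $\zeta_kX_k$ are independent and stationary, with range of dependence $O(2^{-k})$. By Borel–Cantelli, almost surely $\zeta_k\equiv1$ for all large $k$. Hence $\sum(1-\zeta_k)X_k$ can be absorbed into $h$. We may thus assume that $\alpha\le1/2$ and that, with deterministic constants,
$$\|\nabla^jX_k\|_\infty\lesssim2^{k(j-\alpha)},\qquad j=0,1,2.$$

Let $\rho=\tau e$ with $|e|=1$. In this section we **dilate space by $\tau$**. The fields then have period $\tau$, and the norms $H^{\pm1}_\tau$ become $H^{\pm1}$ up to normalization. Limits are taken as $\tau\to\infty$, uniformly in $e$. With $r_k=\tau2^{-k}$, the field $X_k$ has range of dependence $O(r_k)$, and $|\nabla X_k|\lesssim2^{-k\alpha}/r_k$. Write
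$$X^{\rm hi}=\sum_{2^k>\tau}X_k,\qquad X^{\rm mid}=\sum_{\tau^{\alpha/2}<2^k\le\tau}X_k,\qquad X^{\rm lo}=h+\sum_{2^k\le\tau^{\alpha/2}}X_k .$$
For a vector field $b$, set
$$\mathcal L[b]=(\nabla+e+b)\cdot e^{X^{\rm hi}}(\nabla+e-b),\qquad \Delta_e=(\nabla+e)^2 .$$
Multiplying the dilated operator $\tau^{-2}L_\rho$ on both sides by $e^{-(X^{\rm mid}+X^{\rm lo})/2}$ gives
$$\mathcal L:=\mathcal L\big[\tfrac12\nabla(X^{\rm mid}+X^{\rm lo})\big].$$
This factor and its inverse are uniformly bounded and uniformly Lipschitz. It therefore suffices to prove estimates for $\mathcal L$.

Fix an even integer $N\ge8/\alpha^2$, and put $\Theta=\tau^{1/N}$ and $\ell_i=\Theta^i$ for $0\le i\le N$. Let $\mathcal L_i=\mathcal L[b_i]$, where $b_i$ is half the sum of $\nabla X_k$ over those $k$ in $X^{\rm mid}$ with $r_k\le\ell_i$. These $k$ satisfy $2^{-k\alpha}\le\Theta^{-4}$, so
$$\|\mathcal L_0-\Delta_e\|\lesssim\Theta^{-3},\qquad\|\mathcal L_{i+1}-\mathcal L_i\|\lesssim\Theta^{-3}/\ell_{i+1}. \tag{3.1}$$
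The low frequencies are negligible:
$$\|\mathcal L-\mathcal L_N\|=o(1/\tau). \tag{3.2}$$
To see this, let $b=\frac12\nabla X^{\rm lo}=O(\tau^{\alpha/2-1})$. The bilinear form of the difference is
$$\int e^{X^{\rm hi}}\big(b\cdot\nabla(vw)-(2b\cdot b_N+|b|^2)vw\big).$$
Since $X^{\rm hi}$ and $b_N$ are $O(\tau^{-\alpha})$, it equals $\int b\cdot\nabla(vw)$ up to a form of norm $o(1/\tau)$. Mollifying $h$ at the original scale $\tau^{-\alpha/2}$ changes $b$ by $o(1/\tau)$. After this change $\operatorname{div}b=O(\tau^{\alpha-2})$, and an integration by parts proves (3.2).

We call a convolution operator $P$, depending on $\rho$, *effective* if
$$P=\Delta_e+\sum_{i<N}S_i,$$
where $S_i$ is a convolution operator of range $O(\ell_i)$ with $\|S_i\|=o(1/\ell_i)$. By (2.2) and ellipticity, an effective operator satisfies
$$\|[P-\Delta_e,f]\|\le o(1)\|\nabla f\|_\infty,\qquad\|u\|_{H^1}\lesssim\|u\|_{L^2}+\|Pu\|_{H^{-1}}. \tag{3.3}$$
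Let $\mathcal R=\mathbb Z^d\cup\{\sqrt j\,e:j\in\mathbb N,\ e\in\mathfrak E\}$.

**Proposition 3.1.** *There is a deterministic effective operator $P$ such that almost surely the following holds for every $h\in C^1$, as $\rho\to\infty$ in $\mathcal R$. For each $\varphi\in H^1$ there is $u\in H^1$ with*
$$\|u-\varphi\|_{H^1}\le o(1)\|\varphi\|_{H^1},\qquad\|Pu-\mathcal L\varphi\|_{H^{-1}}\le o(1)\big(\|\mathcal L\varphi\|_{H^{-1}}+\tau^{-1}\|\varphi\|_{H^1}\big). \tag{3.4}$$
*Moreover,*
$$\sup_x\|\varphi\|_{H^1(B(x,1))}\lesssim(\log\tau)^{N/2}\big(\|\mathcal L\varphi\|_{H^{-1}}+\tau^{-1}\|\varphi\|_{H^1}\big). \tag{3.5}$$
*All bounds are uniform in $\varphi$.*

### 3.2 Parametrices of Finite Range

We write $\|u\|_{P,\ell}=\|Pu\|_{H^{-1}}+\ell^{-1}\|u\|_{H^1}$.

**Lemma 3.2.** *Let $P$ be effective, let $\tau$ be large and let $1\le\ell\le\ell'\le\tau$.*

*(i) If $\chi$ is a cutoff at scale $\ell$, then $\|\chi u\|_{H^1}\lesssim\ell\sqrt{\log\tau}\,\|u\|_{P,\ell'}$.*

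*(ii) There is a convolution operator $\Gamma$ of range $\ell'$ such that $\Pi=1-P\Gamma$ has a uniformly bounded symbol, and*
$$\|\Gamma F\|_{P,\ell'}\lesssim\|F\|_{H^{-1}},\qquad\|\Pi u\|_{P,\ell'}\lesssim\|u\|_{H^1}/\ell' .$$

*Proof.* The symbol of $\Delta_e$ is $p_0(\xi)=1-|\xi|^2+2ie\cdot\xi$. The symbol of $S_i$ is bounded by $\|S_i\|\langle\xi\rangle^2$. By Bernstein's inequality its gradient is $O(\ell_i\|S_i\|\langle\xi\rangle^2)$. Hence the symbol $p$ of $P$ satisfies
$$|p-p_0|+|\nabla(p-p_0)|\le o(1)\langle\xi\rangle^2 .$$
Put $\omega=|p|/\langle\xi\rangle^2$. This function is uniformly Lipschitz, and it is bounded below outside any fixed neighbourhood of the sphere $\{p_0=0\}$. Near that sphere, $(\operatorname{Re}p,\operatorname{Im}p)$ can be completed to uniformly bi-Lipschitz local coordinates. For every ball $D$ of radius $r\le1$ and every $t>0$ we get
$$|\{\omega<t\}\cap D|\lesssim t^2r^{d-2}.$$
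Let $k_\ell(\xi)=\ell^d\langle\ell\xi\rangle^{-d-1}$. Summing over dyadic values of $t$ and over balls of radius $1/\ell$ gives
$$k_\ell*\omega^{-1}\lesssim\ell,\qquad k_\ell*(\omega+1/\ell')^{-2}\lesssim\ell^2\log\tau. \tag{3.6}$$

For (i), let $f=(\omega+1/\ell')\langle\xi\rangle|\hat u|$, so that $\|f\|_{L^2}\asymp\|u\|_{P,\ell'}$. By Cauchy–Schwarz,
$$\langle\xi\rangle^2|\widehat{\chi u}|^2\lesssim\big(k_\ell*(\omega+1/\ell')^{-2}\big)\,(k_\ell*f^2).$$
Now integrate and use (3.6).

For (ii), choose an even $\theta\in C_c^\infty(B(0,1))$ with $\theta(0)=1$. Let $\Gamma$ have the kernel $\theta(x/\ell')\mathcal F^{-1}(1/p)$. Its symbol is $\vartheta*(1/p)$, where $\int\vartheta=1$ and $\vartheta$ decays rapidly at scale $1/\ell'$. By (3.6), $|\hat\Gamma|\lesssim\ell'\langle\xi\rangle^{-2}$. Furthermore,
$$\hat\Pi(\xi)=\int\vartheta(\xi-\eta)\frac{p(\eta)-p(\xi)}{p(\eta)}\,d\eta,\qquad\Big|\frac{p(\eta)-p(\xi)}{p(\eta)}\Big|\lesssim\frac{|\xi-\eta|\langle\xi-\eta\rangle^2}{\omega(\eta)} .$$
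Thus $|\hat\Pi|\lesssim1$ by (3.6). Using $\omega(\xi)\lesssim\omega(\eta)+|\xi-\eta|$ in the same integral gives $\omega|\hat\Pi|\lesssim1/\ell'$. Together with $p\hat\Gamma=1-\hat\Pi$, these bounds prove (ii). ∎

### 3.3 The Iteration

For a random operator we write $T\prec a$ if $(\mathbb E\|T\|^q)^{1/q}\le C_{q,\epsilon}\tau^\epsilon a$ for all $q<\infty$ and $\epsilon>0$.

*Proof of Proposition 3.1.* We construct operators $A_i$ on $H^1$ and $B_i$ on $H^{-1}$, and deterministic effective operators $P_i$, such that
$$B_i\mathcal L_iA_i=P_i+V_i,\qquad V_i\prec\Theta^{-3}/\ell_i. \tag{3.7}$$
Each of $A_i,B_i,V_i$ will be a sum of products of $\mathcal L_0,\dots,\mathcal L_i$ and deterministic convolution operators of range $O(\ell_i)$. The numbers of terms and factors depend only on $N$. We start with $A_0=B_0=1$ and $P_0=\Delta_e$, which is allowed by (3.1).

*Step 1: the algebraic step.* Suppose that (3.7) holds for some $i<N$. By stationarity, $S_i=\mathbb EV_i$ is a convolution operator. It has range $O(\ell_i)$ and norm $O(\Theta^{-2}/\ell_i)$. Put
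$$P_{i+1}=P_i+S_i,\qquad W=V_i-S_i .$$
Let $\Gamma,\Pi$ be given by Lemma 3.2 for $P_{i+1}$ and $\ell'=\ell_{i+1}$. Since $P_{i+1}\Gamma=\Gamma P_{i+1}=1-\Pi$,
$$(1-\Pi W\Gamma)(P_{i+1}+W)(1-\Gamma W)=P_{i+1}+\Pi W\Pi-W\Gamma W-\Pi W\Gamma(\Pi W-W\Gamma W).$$
Set $A_{i+1}=A_i(1-\Gamma W)$ and $B_{i+1}=(1-\Pi W\Gamma)B_i$.

The norm of $\Gamma:H^{-1}\to H^1$ is $O(\ell_{i+1})$. Hence the terms containing $W$ at least twice are $\prec\Theta^{-4}/\ell_{i+1}$. By (3.1),
$$B_{i+1}(\mathcal L_{i+1}-\mathcal L_i)A_{i+1}\prec\Theta^{-3}/\ell_{i+1}.$$
To close the induction, it remains to prove
$$\Pi W\Pi\prec\Theta^{-3}/\ell_{i+1}. \tag{3.8}$$

*Step 2: the stochastic estimate.* Take a partition of unity $(\chi_z)$ by translates of a cutoff at scale $\ell_i$, indexed by a grid whose spacing is comparable to $\ell_i$ and divides $\tau/2$. Let $T_z=\Pi W\chi_z\Pi$.

Group the grid points into cubes $Q$ of side $\tau/2$. Since $\Pi$ has range $O(\tau)$, (2.1) gives
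$$\|\Pi W\Pi\|\lesssim\sup_Q\Big\|\sum_{z\in Q}T_z\Big\|.$$
By periodicity, only $2^d$ cubes need to be considered.

The operator $T_z$ is centred. It depends only on the fields $X_k$ with $r_k\le\ell_i$, restricted to a ball of radius $O(\ell_i)$ around $z$. We can therefore split the grid points of $Q$ into $O(1)$ classes, within each of which the $T_z$ are independent.

Choose cutoffs $\tilde\chi_z$ at scale $\ell_i$ with $W\chi_z=\tilde\chi_zW\chi_z$. By Lemma 3.2, $\tilde\chi_z\Pi$ has norm $O(\Theta^{-1}\sqrt{\log\tau})$ on $H^1$. Applying this to the transposed operators gives the same bound for $\Pi\tilde\chi_z$ on $H^{-1}$. With (2.1) we obtain
$$\sum_z\|T_zu\|_{H^{-1}}^2\lesssim\Theta^{-2}(\log\tau)\|W\|^2\|u\|_{H^1}^2, \tag{3.9}$$
and likewise for the transposes of the $T_z$.

To reduce to matrices, view $\sum_{z\in Q}T_z$ as a bilinear form on $H^1_0(D)$, where $D$ is a sufficiently large ball of radius $O(\tau)$. This changes its norm by a bounded factor. Let $\mathsf E$ be the projection onto the Dirichlet eigenfunctions of $D$ with eigenvalue at most $\tau^2$. Its rank is $O(\tau^{2d})$. By (3.3) and Lemma 3.2,
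$$\|\Pi(1-\mathsf E)u\|_{H^1}\lesssim\|(1-\mathsf E)u\|_{L^2}+\ell_{i+1}^{-1}\|u\|_{H^1}\lesssim\Theta^{-1}\|u\|_{H^1},$$
and the same holds for the transpose of $\Pi$. Inserting $\mathsf E$ in both arguments thus costs $O(\Theta^{-1}\|W\|)$. Now (2.3) and (3.9) prove (3.8).

*Step 3: conclusion.* By (3.7) and Borel–Cantelli, almost surely $\|V_i\|\le\Theta^{-2}/\ell_i$ for all $i\le N$ and all large $\rho\in\mathcal R$. This event does not involve $h$. On it, $A_N$ and $B_N$ differ from the identity by $O(\Theta^{-1})$. Taking $P=P_N$ and $u=A_N^{-1}\varphi$, we obtain (3.4) from (3.2) and (3.7).

For (3.5) it suffices to prove by induction that
$$\|A_iu\|_{H^1(B(x,1))}\lesssim(\log\tau)^{i/2}\|u\|_{P_i,\ell_i}.$$
The case $i=0$ is trivial. Let $u'=u-\Gamma Wu$. Since $\|W\|\le1/\ell_{i+1}$, Lemma 3.2(ii) gives $\|u'\|_{P_{i+1},\ell_{i+1}}\lesssim\|u\|_{P_{i+1},\ell_{i+1}}$.

On $B(x,1)$ we have $A_{i+1}u=A_i\chi u'$ for a cutoff $\chi$ at scale $\ell_i$. The operator $P_{i+1}$ has range $O(\ell_i)$, and $\|[P_{i+1},\chi]\|\lesssim1/\ell_i$. For a larger cutoff $\tilde\chi$ at the same scale, Lemma 3.2(i) therefore gives
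$$\|\chi u'\|_{P_i,\ell_i}\lesssim\|P_{i+1}u'\|_{H^{-1}}+\ell_i^{-1}\|\tilde\chi u'\|_{H^1}\lesssim\sqrt{\log\tau}\,\|u'\|_{P_{i+1},\ell_{i+1}}.$$
This completes the induction. ∎

## 4 The Carleman Estimates

We now prove Theorem 1.2. We work on the event of Proposition 3.1, and the rest of the argument is deterministic.

### 4.1 Linear Weights

*Proof of (C2).* Let $\chi\ge0$ be a smooth periodic function of mean $3$ that vanishes on $\mathcal O$. Approximate $3-\chi$ within $1$ by a trigonometric polynomial of mean zero. Since $e\cdot k\neq0$ for $k\in\mathbb Z^d\setminus\{0\}$, this polynomial equals $e\cdot\nabla f$ for a smooth periodic $f$. After dilation,
$$\tau\,e\cdot\nabla f\ge2-\chi,\qquad|f|+\tau|\nabla f|\lesssim1 .$$

Suppose first that $\tau e\in\mathcal R$, and let $u$ be associated with $\varphi$ as in (3.4). The skew-adjoint part $Q$ of $P$ satisfies $\|Qu\|_{H^{-1}}\le\|Pu\|_{H^{-1}}$. By (3.3), $[Q,f]=2e\cdot\nabla f+o(1/\tau)$. The identity $\langle[Q,f]u,u\rangle=-2\langle Qu,fu\rangle$ now gives
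$$\|u\|_{L^2}^2\lesssim\tau\|Pu\|_{H^{-1}}\|u\|_{H^1}+\int\chi u^2+o(1)\|u\|_{H^1}^2 .$$
Since $\chi\varphi=0$, the integral is at most $o(1)\|u\|^2_{H^1}$. Hence $\|u\|_{H^1}\lesssim\tau\|Pu\|_{H^{-1}}$ by (3.3), and $\|\varphi\|_{H^1}\lesssim\tau\|\mathcal L\varphi\|_{H^{-1}}$ by (3.4). This is the first estimate in (C2), and (3.5) then gives the second.

Every large $\tau$ is within $o(1)$ of some $\sqrt j$. The corresponding change in $L_{\tau e}:H^1_\tau\to H^{-1}_\tau$ has norm $o(1/\tau)$ and is absorbed by the first estimate. ∎

### 4.2 Strictly Pseudoconvex Weights

*Proof of (C1).* We apply Hörmander's commutator argument [Hö, Ch. VIII] to $P$. Let $a$ be a Carleman weight at every point of a neighbourhood of a closed ball $\bar D$, and denote the Carleman parameter by $s$.

Fix $M\ge1$ and $x_1$ near $\bar D$. Let $\rho=\tau e\in\mathbb Z^d$ be closest to $-s\nabla a(x_1)$, and put $\ell=\sqrt\tau=\ell_{N/2}$. Then
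$$e^{sa}Le^{-sa}=e^qL_\rho e^{-q},\qquad q=sa+\rho\cdot x+\text{const},\quad q(x_1)=0.$$
Use dilated variables centred at $x_1$. On $B(0,4M\ell)$, which is the only region that matters, we have
$$|q|+\ell|\nabla q|\le C_M,\qquad\nabla^2q=\ell^{-2}(H+o(1)),\qquad H=\nabla^2a(x_1)/|\nabla a(x_1)| .$$
The higher derivatives of $q$ are $O(\ell^{-4})$. In the following, $o(1)$ may depend on $M$, but implicit constants do not. All bounds are uniform in $x_1$.

Let $S=\sum_{i<N/2}S_i$ and $P'=\Delta_e+S$. Then $S$ has range $o(\ell)$, and $\|P-P'\|=o(1/\ell)$. Put $\mathcal P=(\nabla+e-\nabla q)^2+S$. We claim that
$$\|w\|_{H^1}\lesssim\ell\|\mathcal Pw\|_{H^{-1}},\qquad w\in H^1_0(B(0,2M\ell)). \tag{4.1}$$

Let $v$ be the convolution of $w$ with a fixed mollifier whose Fourier transform has no zero in $\{|\xi|\le2\}$. Every Sobolev norm of $v$ is $O(\|w\|_{H^1})$. The coefficients of $\mathcal P-S$ have gradients $O(\ell^{-2})$, so
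$$\|\mathcal Pv\|_{L^2}\lesssim\|\mathcal Pw\|_{H^{-1}}+\ell^{-2}\|w\|_{H^1}.$$
The operator $S$ commutes with $S^*$ and with derivatives. By (2.2), its commutators with these coefficients have norm $o(\ell^{-2})$. Computing the commutator of the differential parts, we find
$$\|\mathcal Pv\|_{L^2}^2\ge\langle[\mathcal P^*,\mathcal P]v,v\rangle=\frac8{\ell^2}\int\big(H(\nabla v,\nabla v)+H(e,e)v^2\big)+o(\ell^{-2})\|w\|_{H^1}^2 .$$
By Definition 2.1, $H(\xi,\xi)+H(e,e)\ge c-C|p_0(\xi)|^2$ for some $c>0$. Also $\|\Delta_ev\|_{L^2}\le\|\mathcal Pv\|_{L^2}+o(1)\|w\|_{H^1}$. It follows that
$$\|v\|_{L^2}\lesssim\ell\|\mathcal Pw\|_{H^{-1}}+o(1)\|w\|_{H^1}.$$
Since $\|w\|_{H^1}\lesssim\|v\|_{L^2}+\|\Delta_ew\|_{H^{-1}}$, this proves (4.1). By (2.2), the estimate (4.1) also holds with $e^qP'e^{-q}$ in place of $\mathcal P$.

Now let $\varphi\in H^1_0(B(0,M\ell))$ and take $u$ from (3.4). Let $\chi$ be a cutoff supported in $B(0,2M\ell)$ and equal to one on $B(0,3M\ell/2)$. Then $[P',\chi]\varphi=0$, so that
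$$P'\chi u=\chi Pu-\chi(P-P')u+[P',\chi](u-\varphi).$$
This differs from $\mathcal L\varphi$ by at most $o(1)(\|\mathcal L\varphi\|_{H^{-1}}+\ell^{-1}\|\varphi\|_{H^1})$ in $H^{-1}$. Apply (4.1) to $e^q\chi u$. The factors $e^{\pm q}$ are bounded in terms of $M$, so the errors can be absorbed, and we get
$$\|e^q\varphi\|_{H^1}\lesssim\ell\|e^q\mathcal L\varphi\|_{H^{-1}}.$$

In the original variables this reads $\|\psi\|_{H^1_s}\lesssim s^{1/2}\|e^{sa}Le^{-sa}\psi\|_{H^{-1}_s}$ for $\psi$ supported in a ball of radius $cMs^{-1/2}$. Take a partition of unity at this scale. Its commutators with $e^{sa}Le^{-sa}$ have norm $O(M^{-1}s^{-1/2})$ from $H^1_s$ to $H^{-1}_s$. By (2.1), every $\psi\in H^1_0(D)$ satisfies
$$\|\psi\|_{H^1_s}\lesssim s^{1/2}\|e^{sa}Le^{-sa}\psi\|_{H^{-1}_s}+M^{-1}\|\psi\|_{H^1_s}.$$
Choosing first $M$ and then $s$ large proves (C1), and with it Theorem 1.2. ∎

## 5 Continuation of the Mixed Green Function

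From now on $\gamma_1,\gamma_2$ are admissible, with operators $L_1,L_2$. This section uses only (C1).

A *bi-solution* is a continuous function $U(x,y)$ on an open set that solves $L_2U=0$ in $x$ and $L_1U=0$ in $y$. By Caccioppoli's inequality in each variable, $\nabla_x\nabla_yU\in L^2_{\rm loc}$. Applying unique continuation in one variable at a time shows that bi-solutions also have the unique continuation property. We write $(A\times B)^*$ for the set of pairs in $A\times B$ with $x\ne y$.

### 5.1 Extension across a Hypersurface

We call a smooth function $\Phi$ *split convex* at a zero $(x_0,y_0)$ if $\Phi(x,y)\ge a(x)+b(y)$ nearby, where $a$ and $b$ are Carleman weights at $x_0$ and $y_0$ that vanish at these points.

**Lemma 5.1.** *Let $\Phi$ be split convex at $z_0$, and let $U$ be a bi-solution on $\{\Phi>0\}$ near $z_0$. Then $U$ extends as a bi-solution to a neighbourhood of $z_0$.*

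*Proof.* Choose $\sigma>0$ so that $a'=a-\sigma|x-x_0|^2$ is still a Carleman weight at $x_0$. Let $D=B(x_0,r)$ be a small ball on which (C1) holds for $a'$ and $L_2$, and put $c=\sigma r^2/4$. Let $\chi\in C_c^\infty(D)$ equal one on $B(x_0,r/2)$. Let $D_0\subset B(x_0,r/2)$ be a concentric ball on which $a'>-c/4$.

Let $\psi\in H^{-1}$ have compact support in $D_0$. By (C1) and Hahn–Banach, there are $v_\tau$ with $L_2v_\tau=\psi$ in $D$ and
$$\|e^{-\tau a'}v_\tau\|_{H^1(D)}\le\tau^C\|e^{-\tau a'}\psi\|_{H^{-1}}. \tag{5.1}$$
The distribution $\mu_\tau=\psi-L_2(\chi v_\tau)$ is supported where $a'\le a-c$. Allowing $C$ to increase, we obtain
$$\|e^{-\tau a}\chi v_\tau\|_{H^1}\lesssim\tau^Ce^{c\tau/4}\|\psi\|_{H^{-1}},\qquad\|e^{-\tau a}\mu_\tau\|_{H^{-1}}\lesssim\tau^Ce^{-3c\tau/4}\|\psi\|_{H^{-1}}. \tag{5.2}$$
Make the same construction in $y$ for $b$ and $L_1$, with the same $\sigma$ and $r$. Denote the resulting objects by $D',D_0',\chi',\psi',v'_\tau,\mu'_\tau$.

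Let $0<\eta<c/2$. Let $\zeta$ be a smooth function of $a+b$ that vanishes for $a+b\le\eta/2$ and equals one for $a+b\ge\eta$. For $k\in H^1$ with compact support in $D$,
$$\langle\zeta U(\cdot,y),L_2k\rangle=\int\gamma_2\nabla_x\zeta\cdot(k\nabla_xU-U\nabla k)\,dx .$$
The integrand is supported where $a+b\le\eta$. Hence, for $\mu'\in H^{-1}$ with compact support in $D'$,
$$|\langle\zeta U,L_2k\otimes\mu'\rangle|\lesssim\tau^Ce^{\eta\tau}\|e^{-\tau a}k\|_{H^1}\|e^{-\tau b}\mu'\|_{H^{-1}}. \tag{5.3}$$
The same holds with the variables exchanged.

Put $I_\tau=\langle\zeta U,\mu_\tau\otimes\mu'_\tau\rangle$. Since $\mu_{\tau+1}-\mu_\tau=L_2(\chi v_\tau-\chi v_{\tau+1})$, the bounds (5.2) and (5.3) give
$$|I_{\tau+1}-I_\tau|\lesssim\tau^Ce^{(\eta-c/2)\tau}\|\psi\|_{H^{-1}}\|\psi'\|_{H^{-1}}.$$
So $I_\tau$ has a limit $I(\psi,\psi')$ along the integers. By the same estimate, the limit is the same for all choices of $v_\tau,v'_\tau$ with the growth rates in (5.2). Thus $I$ is a bounded bilinear form.

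If $\psi=L_2\varphi$ with $\varphi\in H^1$ compactly supported in $D_0$, we may take $v_\tau=\varphi$, and then $I=0$. The same holds in the second variable. Hence $I$ is represented in each variable by a solution. Choose compactly supported $\psi_x,\psi'_y\in L^2$, locally bounded in $x$ and $y$, that represent evaluation of solutions at $x$ and $y$. Then $U'(x,y)=I(\psi_x,\psi'_y)$ is a bi-solution on $D_0\times D'_0$ and is the kernel of $I$.

Finally, suppose that $a'+b>\eta$ on $\operatorname{supp}\psi\times\operatorname{supp}\psi'$. Write
$$\psi\otimes\psi'-\mu_\tau\otimes\mu'_\tau=L_2(\chi v_\tau)\otimes\psi'+\mu_\tau\otimes L_1(\chi'v'_\tau).$$
By (5.1)–(5.3), both terms on the right tend to zero when paired with $\zeta U$. Therefore $U'=U$ on $\{a'+b>\eta\}$.

The balls $D_0,D_0'$ do not depend on $\eta$. Fix a neighbourhood of $z_0$ in $D_0\times D'_0$ in which $\{\Phi>0\}$ is connected, and take $\eta$ so small that it meets $\{a'+b>\eta\}$. Unique continuation completes the proof. ∎

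The next lemma makes this extension global.

**Lemma 5.2.** *Let $K=K_1\times K_2$ be compact. Let $\Phi_\lambda(z)$, $0\le\lambda\le\Lambda$, be jointly continuous and non-decreasing in $\lambda$, and put $Z_\lambda=K\cap\{\Phi_\lambda\ge0\}$. Assume the following.*

- *$Z_0$ is empty.*
- *Near $Z_\lambda$, the function $\Phi_\lambda$ is smooth, and both $\nabla_x\Phi_\lambda$ and $\nabla_y\Phi_\lambda$ are non-zero.*
- *$\Phi_\lambda$ is split convex at each of its zeros in $K$.*

*If $U_0$ is a bi-solution near $Z_\Lambda\cap\partial K$, then there is a bi-solution near $Z_\Lambda$ that agrees with $U_0$ near $Z_\Lambda\cap\partial K$. Its germ along $Z_\Lambda$ is unique.*

*Proof.* Every component of $Z_\lambda$ meets $\partial K$, because $\Phi_\lambda$ has no local maximum. This gives uniqueness for each $\lambda$.

By compactness, existence for one value of $\lambda$ implies existence for slightly larger values. It remains to prove existence for $\lambda$, given existence for all smaller values. The solutions for smaller values define compatible germs at all points of $Z^+=K\cap\{\Phi_\lambda>0\}$. At a zero of $\Phi_\lambda$ in the interior of $K$, Lemma 5.1 extends them.

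At a zero $z=(x_0,y_0)\in\partial K$ we use $U_0$. We must check that it induces the given germs at points $(x,y)\in Z^+$ close to $z$. Suppose that $x_0\in\partial K_1$; the other case is symmetric. First move $y$ a fixed small distance in the direction $\nabla_y\Phi_\lambda(z)$, and then move $x$ to $x_0$. If $(x,y)$ is close enough to $z$, this path stays in $\{\Phi_\lambda>0\}$ and in the domain of $U_0$. The two germs agree where the path first meets $\partial K$, and hence at $(x,y)$.

These local extensions are compatible along $Z_\lambda$, since interior zeros are limits of points of $Z^+$. Choose $r_z$ such that the extension at $z$ is defined, and induces the given germs, on $B(z,3r_z)$. By unique continuation, the extensions agree on all intersections of the balls $B(z,r_z)$. They therefore define a bi-solution near $Z_\lambda$. ∎

### 5.2 Extension up to the Diagonal

**Lemma 5.3.** *Let $B$ be an open ball and $p\in\partial B$. Let $U_0$ be a bi-solution on the set of pairs $x\ne y$ near $p$ with $x\in B$ or $y\in B$. Then there are a ball $D\ni p$ and a bi-solution on $(D\times D)^*$ that agrees with $U_0$ whenever $x\in B$ or $y\in B$.*

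*Proof.* Split convexity is conformally invariant. After an inversion and a similarity, we may use coordinates in which $p=0$ and the complement of $B$ is the ball
$$\mathfrak B=\{x:x_d\ge|x|^2/2\}.$$
Fix $r\le1/10$ so small that the hypothesis holds on $B(0,3r)$, and put $\Sigma=\mathfrak B\cap\{|y|=r\}$.

*Step 1: extension near $\{0\}\times\Sigma$.* Let
$$K_1=\{|x|\le r/4\},\qquad K_2=\{r/2\le|y|\le2r,\ y_d\ge r^2/16\}.$$
The function $b_0=r^2/8-(|y|-r)^2+ry_1/100$ has no critical point in $K_2$. It is positive for $|y|=r$ and negative on $\mathfrak B\cap\partial K_2$. Choose $M$ so that $b=e^{Mb_0}-1$ is a Carleman weight on $K_2$.

The function $a=M'(e^{-x_d}-1)$ is a Carleman weight and is non-positive on $\mathfrak B$. For large $M'$ we have $a+b<0$ on $\partial K\cap(\mathfrak B\times\mathfrak B)$. Lemma 5.2 therefore applies to $\Phi_\lambda=a+b+\lambda-\Lambda$, where $\Lambda>\max_K(a+b)$. It gives a bi-solution $U_1$ near $K\cap\{a+b\ge0\}$. This set contains $B(0,\delta)\times Q$ for some $\delta<r/4$ and some neighbourhood $Q$ of $\Sigma$.

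If $x\in B(0,\delta)\setminus\mathfrak B$, then decreasing $x_d$ keeps $x$ outside $\mathfrak B$, increases $a$ and leads to $\partial K_1$. Hence $U_1=U_0$ on $(B(0,\delta)\setminus\mathfrak B)\times Q$. By unique continuation in $x$, they also agree on $B(0,\delta)\times(Q\setminus\mathfrak B)$. We can thus extend $U_0$ to $B(0,\delta)\times Q$, and in the same way to $Q\times B(0,\delta)$.

*Step 2: shrinking the separation.* Let $\delta'=\delta^2/4$, and let $w\ge0$ be a smooth convex function on $\mathbb R$ that is positive exactly on $(-\infty,\delta')$. Consider on $\mathbb R^d$ the metrics
$$g_\lambda=e^{2w_\lambda}dx^2,\qquad w_\lambda(x)=|x|^2+\lambda w(x_d).$$
They are complete. The sectional curvature of a plane $\pi$ is
$$-e^{-2w_\lambda}\big(\operatorname{tr}_\pi\nabla^2w_\lambda+|\nabla_{\pi^\perp}w_\lambda|^2\big)<0 .$$
By the Cartan–Hadamard theorem, $\Phi_\lambda=\operatorname{dist}_{g_\lambda}-1$ is smooth off the diagonal, with non-zero gradient in each variable.

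At a zero of $\Phi_\lambda$, use normal coordinates $(s,v)$ at $x_0$ and $(s',v')$ at $y_0$. Here $s,s'$ point outwards along the joining geodesic and $v,v'$ are orthogonal to it. By the second variation formula,
$$\Phi_\lambda=s+s'+\tfrac12 J(v,v')+\text{cubic terms},$$
where $J$ is the index form of the Jacobi field with end values $v,v'$. Negative curvature makes $J$ positive definite. For small $c>0$ we therefore have, near the zero,
$$\Phi_\lambda\ge(s+2c|v|^2-cs^2)+(s'+2c|v'|^2-cs'^2).$$
Both summands are Carleman weights for $g_\lambda$, and hence for the Euclidean metric. Thus $\Phi_\lambda$ is split convex.

Now take $K_1=K_2=\{|x|\le r\}$. Every segment in this ball has $g_0$-length less than one, so $Z_0$ is empty. If $x,y\in\mathfrak B\setminus B(0,\delta)$, then $w$ vanishes on the segment between them, so $(x,y)\notin Z_\lambda$. By Step 1, $U_0$ is therefore defined near $Z_\lambda\cap\partial K$ for every $\lambda$.

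Lemma 5.2 gives compatible bi-solutions near all the sets $Z_\lambda$. As $\lambda\to\infty$, their interiors cover $(D\times D)^*$, where $D=B(0,\delta')$.

For large $\lambda$, the path $((0,\dots,0,-t),0)$ with $\delta'/2\le t\le r$ lies in $Z_\lambda$ and ends on $\partial K$. The extension thus agrees with $U_0$ near its initial point. The set of pairs in $(D\times D)^*$ with a point outside $\mathfrak B$ is connected, so the two agree on all of it. ∎

### 5.3 The Transfer Operator

Assume now that $\mathcal N^E_{\gamma_1}=\mathcal N^E_{\gamma_2}$. We may take $E$ to be a small ball. Let $E_0\subset E$ be a concentric closed ball, and put $\mathcal M=\mathbb T^d\setminus E_0$ and $E^\circ=E\setminus E_0$. Fix a smooth function $\eta$ supported in $E_0$ with integral one. Define $G_j$ by
$$L_jG_jF=F-\langle F,1\rangle\eta,\qquad\langle\eta,G_jF\rangle=0 .$$
These operators are symmetric. Their kernels solve $L_j$ in each variable on $(\mathcal M\times\mathcal M)^*$, and they agree on $E\times E$ by hypothesis.

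For $\varphi\in C_c^\infty(E)$ we have $G_2L_1\varphi=G_1L_1\varphi=\varphi-\langle\eta,\varphi\rangle$ on $E$. Applying $L_2$ gives $L_1\varphi=L_2\varphi$. Testing with rapidly oscillating $\varphi$ shows that $\gamma_1=\gamma_2$ on $E$.

Following [O2], we define the mixed Green function by
$$U(x,y)=G_1(x,y)\ \text{ if }x\in E^\circ,\qquad U(x,y)=G_2(x,y)\ \text{ if }y\in E^\circ .$$

**Proposition 5.4.** *The function $U$ extends to a bi-solution on $(\mathcal M\times\mathcal M)^*$.*

*Proof.* Consider connected open sets $O$ with $E^\circ\subset O\subset\mathcal M$ for which $U$ extends to $(O\times\mathcal M)^*\cup(\mathcal M\times O)^*$. The set $E^\circ$ is one of them. For two such sets $O,O'$, the sets $(O\times O')^*$ and $\mathcal M\setminus\{x\}$ are connected, so the extensions agree. Hence there is a largest such $O$.

For $x\in O$ and an $L_1$-solution $u$ near $x$, put
$$Ru(x)=\langle L_1(\chi u),U(x,\cdot)\rangle, \tag{5.4}$$
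where $\chi$ is a cutoff of small support that equals one near $x$. This does not depend on $\chi$, and $Ru$ is an $L_2$-solution. On $E^\circ$ we have $Ru=u$. Unique continuation then gives
$$U(x,y)=R[G_1(\cdot,y)](x)\qquad\text{on }(O\times\mathcal M)^*. \tag{5.5}$$

Suppose that $O\ne\mathcal M$. Then there is a small ball $B\subset O$ with a boundary point $p\in\mathcal M\setminus O$. Lemma 5.3 gives a bi-solution on $(D\times D)^*$ for a ball $D\ni p$. Using it in (5.4), the right-hand side of (5.5) defines a bi-solution on $(D\times\mathcal M)^*$.

This bi-solution equals $U$ for $x\in D\cap B$. By unique continuation it equals $U$ on $(D\times O)^*$, and then on $((D\cap O)\times\mathcal M)^*$. Exchanging the variables and using $G_2$ gives an extension to $(\mathcal M\times D)^*$. The two extensions agree on the connected set $(D\times D)^*$. Thus $O$ can be enlarged to $O\cup D$, which is a contradiction. ∎

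Formula (5.4) now defines a local operator $R$ from $L_1$-solutions to $L_2$-solutions on all open subsets of $\mathcal M$. It is the identity on $E^\circ$, and $R1=1$ by unique continuation. For every small $r>0$, compactness gives
$$|Ru(x)|\le C_r\|u\|_{H^1(B(x,r))},\qquad x\in\mathbb T^d\setminus E. \tag{5.6}$$
So far we have no control of $C_r$ as $r\to0$.

## 6 Identification of the Conductivity

We show that $T=R-\mathrm{Id}$ vanishes. Because $T$ is local, it lifts to the universal cover, where linear weights are available.

Choose a closed ball $E_1\subset E$ with $E_0$ in its interior, and let $\mathcal O\subset\mathbb R^d$ be the preimage of $\mathbb T^d\setminus E_1$. Fix a point outside the preimage of $E$ and take it as the origin. Let $\beta\in(0,1/2)$ be a common Hölder exponent of $\gamma_1$ and $\gamma_2$. For $e\in\mathfrak E$, put
$$\varpi_\tau(x)=e^{\tau e\cdot x}+e^{(\tau+\sigma)e\cdot x}.$$
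The operators $\varpi_\tau^{-1}L_2\varpi_\tau$ and $L_{2,\tau e}$ differ by $O(\sigma/\tau)$ from $H^1_\tau$ to $H^{-1}_\tau$. We fix $\sigma>0$ so small that both estimates in (C2) hold for $\varpi_\tau^{-1}L_2\varpi_\tau$, with larger constants.

**Lemma 6.1.** *Let $\tau$ be large and let $u$ be an $L_1$-solution on $\mathcal O$. Then*
$$|Tu(0)|\lesssim\tau^{d/2-1-\beta}(\log\tau)^C\,\|u/\varpi_\tau\|_{H^1_\tau(\mathcal O)} .$$

*Proof.* Denote the norm on the right by $m$, and assume that it is finite. The function $Tu$ vanishes on the part of $\mathcal O$ lying over $E$. By (5.6) with one fixed $r$, periodicity and Caccioppoli's inequality, $\varphi=Tu/\varpi_\tau$ belongs to $H^1_0(\mathcal O)$. We need no bound on its norm.

The function $g=1-\gamma_2/\gamma_1$ is $\beta$-Hölder and vanishes over $E$. Let $g_\tau$ be its mollification at scale $1/\tau$. Since $L_2Ru=0$ and $L_1u=0$,
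$$L_2Tu=\operatorname{div}(g\gamma_1\nabla u)=\operatorname{div}\big((g-g_\tau)\gamma_1\nabla u\big)+\gamma_1\nabla g_\tau\cdot\nabla u \tag{6.1}$$
on $\mathbb R^d$. Here $|g-g_\tau|\lesssim\tau^{-\beta}$ and $|\nabla g_\tau|\lesssim\tau^{1-\beta}$. Hence $\|\varpi_\tau^{-1}L_2\varpi_\tau\varphi\|_{H^{-1}_\tau}\lesssim\tau^{-\beta}m$. The second estimate in (C2) gives
$$\|Tu\|_{L^2(B(0,1/\tau))}\lesssim\tau^{-1-\beta}(\log\tau)^Cm .$$
By the interior gradient estimate, $|\nabla u|\lesssim\tau^{d/2}m$ on $B(0,1/\tau)$. Local boundedness for (6.1) gives
$$|Tu(0)|\lesssim\tau^{d/2}\|Tu\|_{L^2(B(0,1/\tau))}+\tau^{-1-\beta}\|\nabla u\|_{L^\infty(B(0,1/\tau))},$$
and the lemma follows. ∎

**Proposition 6.2.** *Every $L_1$-solution $u$ near the origin satisfies $Tu(0)=0$.*

*Proof.* Since $T1=0$, we may assume that $u(0)=0$. Let $\chi_\delta$ be a cutoff that equals one on $B(0,\delta)$ and is supported in $B(0,2\delta)$. Near the origin, $|u(x)|\lesssim|x|$ and $|\nabla u|\lesssim1$. A partition of unity on the annulus therefore gives
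$$L_1(\chi_\delta u)=\sum_{e\in\mathfrak E}F_e,\qquad F_e=\operatorname{div}J_e+j_e,\qquad|J_e|+\delta|j_e|\lesssim1,$$
where $J_e$ and $j_e$ are supported in $\{|x|\le2\delta,\ e\cdot x\ge2c\delta\}$ for some $c=c(d)>0$.

Cover $B(0,2\delta)$ by $O((1+\tau\delta)^d)$ balls of radius $1/\tau$. For $\varphi\in H^1_0(\mathcal O)$, the second estimate in (C2), applied to $L_1$ and $-e$, gives
$$\begin{aligned}|\langle F_e,e^{-\tau e\cdot x}\varphi\rangle|&\lesssim e^{-2c\tau\delta}\delta^{d/2}\Big(1+\frac1{\tau\delta}\Big)\|\varphi\|_{H^1_\tau(B(0,2\delta))}\\&\lesssim e^{-c\tau\delta}\,\delta^{d/2-1}\tau^{-1}(\log\tau)^C\|L_{1,-\tau e}\varphi\|_{H^{-1}_\tau}.\end{aligned}$$
This holds for $\tau\ge\tau_0$, with $\tau_0$ independent of $\delta$. By Hahn–Banach there are functions $w^e_\tau$ with $L_1w^e_\tau=F_e$ in $\mathcal O$ and
$$\|e^{-\tau e\cdot x}w^e_\tau\|_{H^1_\tau}\lesssim e^{-c\tau\delta}\,\delta^{d/2-1}\tau^{-1}(\log\tau)^C. \tag{6.2}$$

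For fixed $\delta$, these functions are solutions on $B(0,c\delta/2)$ and tend to zero in $H^1$ there as $\tau\to\infty$. By (5.6), $Tw^e_\tau(0)\to0$.

The differences $w^e_\tau-w^e_{\tau+\sigma}$ are solutions on all of $\mathcal O$. After division by $\varpi_\tau$, their $H^1_\tau$ norms obey the bound in (6.2). Summing Lemma 6.1 over these differences, we find
$$|Tw^e_{\tau_0}(0)|\lesssim\delta^{d/2-1}\sum_{\tau\in\tau_0+\sigma\mathbb N_0}\tau^{d/2-2-\beta}(\log\tau)^{2C}e^{-c\tau\delta}\lesssim\delta^\beta|\log\delta|^{2C}.$$
In the last step we used $d/2-1-\beta>0$.

The function $v=\chi_\delta u-\sum_ew^e_{\tau_0}$ is a solution on $\mathcal O$. By (6.2), its $H^1$ norm on a fixed ball around the origin is $O(\delta^{d/2-1})$. Thus (5.6) gives
$$|Tu(0)|\le|Tv(0)|+\sum_e|Tw^e_{\tau_0}(0)|\lesssim\delta^{d/2-1}+\delta^\beta|\log\delta|^{2C}.$$
Letting $\delta\to0$ proves the claim. ∎

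*Proof of Theorem 1.1.* The origin was an arbitrary point outside $E$, so $R$ is the identity on $\mathcal M$. Hence every local $L_1$-solution in $\mathcal M$ is an $L_2$-solution.

Let $D$ be a small ball with $\bar D\subset\mathcal M$, and let $j\in C^\infty(\partial D)$ have mean zero. The solution of $L_1u=0$ in $D$ with $\gamma_1\partial_nu=j$ belongs to $C^1(\bar D)$, by the Schauder estimate for the conormal problem [ADN]. Since also $L_2u=0$,
$$\int_{\partial D}\frac{\gamma_2}{\gamma_1}\,j=\int_{\partial D}\gamma_2\,\partial_nu=0 .$$
So $\gamma_2/\gamma_1$ is constant on every small sphere in $\mathcal M$, and is therefore constant on $\mathcal M$. It equals one on $E$, which gives $\gamma_1=\gamma_2$. ∎

## Appendix A: Decomposition of Matérn Fields

*Proof of Corollary 1.5.* We use the finite range decomposition of [Ba]. Let $s=\nu+d/2$. Choose an even Schwartz function $\phi\ge0$ whose Fourier transform is supported in $[-1/2,1/2]$, normalized so that $\int_0^\infty t^{2s-1}\phi(t)\,dt=c$. The covariance of $X$ then equals
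$$\int_0^\infty t^{2s-1}\phi\big(t\sqrt{m^2-\Delta}\big)\,dt .$$
Let $\mathcal C_0$ be the part of this integral over $t\ge1$. For $k\ge1$, let $\mathcal C_k$ be the part over $2^{-k}\le t\le2^{1-k}$. Take independent centred Gaussian fields $X_k$ with these covariances. They are smooth and stationary, and $\sum_{k\ge0}X_k$ has the law of $X$.

By finite propagation speed for the Klein–Gordon equation, the kernel of $\mathcal C_k$ vanishes at distances greater than $2^{-k}$ for $k\ge1$. Summing the Fourier series gives $\mathbb E|\nabla^jX_k(x)|^2\lesssim2^{2k(j-\nu)}$ for every $j$. We also have the Sobolev inequality
$$\|f\|_\infty\lesssim2^{kd/q}\big(\|f\|_{L^q}+2^{-k}\|\nabla f\|_{L^q}\big),\qquad q>d .$$
Taking $q$ large and using Gaussian moment bounds shows that $(X_k)_{k\ge1}$ satisfies Assumption 1 for every $\alpha<\nu$.

Absorb $X_0$ into $h$ and apply Theorem 1.2. By Lusin's theorem, the resulting event contains a countable union of compact sets, of full measure in total, on each of which the sum of the series is a continuous map into $C(\mathbb T^d)$. Let $\mathcal X$ be the image of this union. It is $\sigma$-compact, and Theorem 1.1 gives the claimed injectivity.

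Finally, the map $f\mapsto(\mathcal N^E_{e^f}(F_i,F_j))_{i,j}$ is continuous and injective on $\mathcal X$. Its inverse is Borel by the Lusin–Souslin theorem. ∎
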